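\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[bookmarks=false]{hyperref}

\def\rats{{\mathbb Q}}
\def\proj{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\OO{{\mathcal O}}
\def\BB{{\mathcal B}}
\def\Gm{{\mathbb G}_m}
\def\ol#1{\overline{#1}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Ramification in fields of moduli]{Superpolynomial ramification in fields of moduli of three-point covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a proportion at least $1-1/e-o(1)$ of all three-point covers of degree $d$ have a field of moduli of degree at least $d^{\log d/(\log\log d)^3}$ over $\rats$. Thus a positive proportion of dessins d'enfants lie in Galois orbits of superpolynomial size. The bound already holds for the ramification index of a single prime above $p$, where $p$ is slightly smaller than $d$. We also show that the root discriminant of the field of moduli is at least exponential in $d$ for a positive proportion of covers. The proofs rest on an exact formula for the distribution of the conductors that appear in the stable reduction of a random cover.
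\end{abstract}

\maketitle

This paper is about lower bounds for ramification in fields of moduli. A \emph{three-point cover} (or dessin d'enfant) is a connected finite cover of $\proj^1_{\ol{\rats}}$ that is unramified outside $0$, $1$, and $\infty$. Up to isomorphism, there are $(1+o(1))\,d!$ of them of degree $d$. If $M$ is the field of moduli of such a cover, then $[M:\rats]$ is the size of its Galois orbit. Our main result (Theorem \ref{Tmain}) is that a proportion at least $1-1/e-o(1)$ of the three-point covers of degree $d$ satisfy
$$[M:\rats]\geq d^{\,\log d/(\log\log d)^3}.$$
The bound comes from one prime. If $d^{1/2}\leq d-p\leq d^{3/4}$, then a proportion $1/e+o(1)$ of the covers have good reduction at a given place above $p$. For almost all of the others, the ramification index of that place in $M$ is at least the number displayed. By varying $p$, we also find that the root discriminant of $M$ is at least exponential in $d$ for a positive proportion of covers (Theorem \ref{Tdisc}). One expects typical orbits to be far larger than our bound, and the method says nothing about the orbits of the remaining proportion $1/e$.

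The motivation comes from the work of Beckmann, Wewers, and Obus, which bounds ramification in $M$ from above. A prime $p$ is unramified if it does not divide the order of the monodromy group (\cite{Be}), and is at most tamely ramified if it divides that order exactly once (\cite{We}). For $p$-solvable groups with cyclic $p$-Sylow subgroup, the conductor is bounded in \cite{Ob:fm}, using the calculations for radical extensions in \cite{Ob:co}. These results leave open whether $M$ is usually ramified, or even different from $\rats$. Large ramification indices are known for special families, such as the trees of prime degree studied by Zapponi (\cite{Za}), but these families contain a vanishing proportion of all covers. We know of no earlier superpolynomial bound for a positive proportion.

When $d/2<p<d$, the shape of a bad reduction is known from Raynaud (\cite{Ra:sp}) and Wewers (\cite{We}), and Wewers expresses the ramification index in terms of the conductors of its \emph{tails}. Our task is to find out which conductors usually occur. To do so we count the tails, by reducing covers in characteristic zero whose local monodromy contains a $p$-cycle. This idea goes back to Bouw--Pries (\cite{BP}) and Bouw--Osserman (\cite{BO}). We combine it with a known count of differentials with vanishing residues (\cite{GT}, \cite{BR}). Adding a fourth, simple branch point gives a recursion, whose solution is the expansion at infinity of the inverse of an explicit polynomial of degree $p$. Series of this kind also appear in the work of Buryak, Rossi, and Zvonkine (\cite{BR}, \cite{BRZ}) on differentials in characteristic zero.

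We count differentials in \S\ref{Sdiff} and recall the stable reduction in \S\ref{Sstable}. In \S\ref{Sglue} we count the covers with a given reduction, and in \S\ref{Schar} we deduce the exact distribution of the conductors. The estimates of \S\ref{Sest} show that a typical bad reduction has many different conductors, and \S\ref{Smain} turns this into the main theorems.

\section*{Conventions}
Throughout, $p$ is an odd prime and $d=p+r$ with $0<r<p$. We fix an algebraically closed field $k\neq\ol{\FF}_p$ of characteristic $p$. We set $K_0=\Frac(W(k))$, write $K$ for its completed algebraic closure and $\OO$ for the ring of integers of $K$, and fix an embedding $\ol{\rats}\subset K$. A \emph{cover}, with no qualification, has degree $d$ and need not be connected, so it is the same thing as an $S_d$-torsor.

If $f$ is a central element of a group algebra, then $f(h)$ is the coefficient of $h$ in $f$, and $\omega_\chi(f)=\chi(f)/\chi(1)$ for an irreducible character $\chi$. We also write $[1]f$ for $f(1)$. For a Laurent series $A$ in $z^{-1}$, we write $[z^n]A$ for a coefficient and $A_+$ for the polynomial part.

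\section{Differentials with vanishing residues}\label{Sdiff}

\begin{lemma}\label{Lexact}
Let $\eta\neq0$ be a differential on $\proj^1_k$ all of whose residues vanish. Suppose that $\eta$ has $N$ distinct poles, and $\ell\leq p-1$ zeros counted with multiplicity. Then the order of $\eta$ at any point is at most $\ell+1-N$. In particular, if $\eta$ vanishes at no more than one point, then $N=1$.
\end{lemma}

\begin{proof}
We may assume $N\geq2$. Every pole has order at least $2$, and hence at most $\ell$. So $\eta=dR$ for a rational function $R$ of degree $\ell+2-N$. If $\eta$ has order $j\geq0$ at $y$, then $R-R(y)$ vanishes to order at least $j+1$, because $j<p$.
\end{proof}

\begin{definition}\label{Dsolution}
Let $x_1,\ldots,x_m$ be distinct points of the projective line over a field, with $m=3$ or $4$. A \emph{signature} is a tuple of integers $(\ell_1,\ldots,\ell_m;a_1,\ldots,a_n)$ with
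$$0\leq\ell_i\leq p-1,\qquad 2\leq a_j\leq p-1,\qquad \sum\ell_i-\sum a_j=2p-2.$$
Given further distinct points $\tau_1,\ldots,\tau_n$, choose a coordinate $x$ in which all the points are finite, and put
\begin{equation}\label{Eg}
g=\frac{\prod_i(x-x_i)^{\ell_i}}{\prod_j(x-\tau_j)^{a_j}},\qquad
\eta=\frac{g\,dx}{(x-x_{m-1})^p(x-x_m)^p}.
\end{equation}
We call $(\tau_j)$ a \emph{solution} if $\Res_{\tau_j}\eta=0$ for all $j$. It is \emph{simple} if the Jacobian matrix of these $n$ equations is invertible.
\end{definition}

Up to a scalar, $\eta$ does not depend on the coordinate. A solution is simple iff there is no nonzero $\phi=\sum c_j/(x-\tau_j)$ such that $\phi\eta$ has residue zero at every $\tau_j$. Over $k$, we may replace $\eta$ by $g\,dx$ in both conditions, since the poles involved have order at most $p$.

\begin{prop}\label{Psolutions}
Fix a signature and points $x_i\in\proj^1(k)$. In both cases below, every solution is simple and $g\,dx$ is not exact.
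\begin{enumerate}[(i)]
\item If $m=3$, there are $n!\prod_j(a_j-1)$ solutions.
\item Suppose $m=4$, the cross-ratio of the $x_i$ is transcendental over $\FF_p$, $\ell_1\leq1$, $\ell_2\leq p-2$, and $\ell_4=p-1$. Then the number of solutions is
$$n!\prod_j(a_j-1)+\ell_1\sum_j(n-1)!\prod_{i\neq j}(a_i-1).$$
\end{enumerate}
\end{prop}

\begin{proof}
We first see how solutions can degenerate. Take a solution over a complete, algebraically closed valued field with residue field $k$. Assume that the $x_i$ have distinct reductions, except that $x_1$ and $x_2$ coalesce in case (ii). Consider the stable model of the line marked by the $x_i$ and $\tau_j$. Call the component on which $x_1$, $x_{m-1}$, $x_m$ separate the root. On each component, a scalar multiple of $\eta$ has a nonzero reduction. Its order at a special point is the sum of the orders of $\eta$ at the marked points in that direction. Its residue there vanishes unless that direction contains $x_{m-1}$ or $x_m$. By the residue theorem, all residues vanish on every component other than the root.

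By Lemma \ref{Lexact}, an end component other than the root cannot carry only poles of $\eta$. So the only possible node on the root is in the direction of $x_1$. The order there is nonnegative, as there are at least two poles elsewhere. The next component therefore has a pole at this node, and at least two more special points. By Lemma \ref{Lexact}, two of them have nonnegative order. They must be the directions of $x_1$ and $x_2$, so we are in case (ii). The same argument shows that there are no further components.

\emph{To (i):} Here $\eta$ vanishes at most at $x_1$. By Lemma \ref{Lexact}, $\Res_{x_2}\eta\neq0$, so $g\,dx$ is not exact. Suppose $\phi\eta$ has no residue at any $\tau_j$, with $\phi$ as above. For some constant $c$, the form $(\phi-c)\eta$ has no residues at all. It is then $dR$ with
$$\deg R\leq\sum a_j+(p-1-\ell_2)+(p-1-\ell_3)=\ell_1.$$
Since $R-R(x_1)$ vanishes to order at least $\ell_1+1$, we get $\phi=c=0$. So all solutions are simple, and they lift uniquely to $K$. By the first part of the proof, every solution over $K$ reduces to one over $k$. In characteristic zero, the number of differentials with one zero, two poles of unconstrained residue, and $n$ labeled poles of orders $a_j$ and residue zero is $n!\prod(a_j-1)$, up to scalars and automorphisms of the line (\cite[Proposition 4.6]{GT}, \cite[Theorem 4.1]{BR}).

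\emph{To (ii):} Since $\eta$ has a simple pole at $x_4$, the form $g\,dx$ is not exact. The other assertions do not depend on which transcendental cross-ratio we take, so we may let $x_1$ and $x_2$ coalesce over $k((t))$. By Lemma \ref{Lexact}, the component carrying $x_1$ and $x_2$ carries at most $\ell_1$ of the $\tau_j$. If it carries one, of order $a$, then $a\leq\ell_2+1$, and the form on it is $(x-\lambda)(x-1)^{\ell_2}x^{-a}dx$ in a suitable coordinate. The vanishing of its residue is a linear equation in $\lambda$, with the unique root $-(a-1)/(\ell_2+2-a)\neq0,1$. The other $\tau_j$ form a solution on the root as in (i). Conversely, write each $\tau_j$ in the coordinate of its own component. The Jacobian matrix then has block diagonal, invertible reduction. By Hensel's lemma, each such degenerate configuration comes from exactly one solution, which is simple.
\end{proof}

\section{Stable reduction}\label{Sstable}

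Fix $x_1,\ldots,x_m\in\proj^1(W(k))$ with distinct reductions $\ol{x}_i$, and consider a cover of $\proj^1_K$ unramified outside the $x_i$. It has \emph{good reduction} if it extends to a tame cover of $\proj^1_\OO$, and \emph{bad reduction} otherwise. We call $x_i$ \emph{wild} if the local monodromy there has order divisible by $p$. This forces bad reduction.

We recall the structure of a bad reduction from \cite{Ra:sp} and \cite[Lemma 1.4, Propositions 1.7 and 1.8]{We}. These sources treat connected Galois covers branched at every $x_i$. We apply them to a component of the product of our $S_d$-torsor with a fixed cyclic cover of prime degree greater than $d$, branched exactly at the $x_i$.

The base of the stable reduction is a tree of projective lines, rooted at the special fiber of $\proj^1_\OO$. Its ends, other than the root, are the \emph{tails}. The other components are \emph{interior}, and each has at least three special points. A wild $x_i$ specializes to an interior component. Any other $x_i$ specializes to a tail, which is called \emph{primitive}. The remaining tails are \emph{new}. Over a tail, the reduction is wildly ramified at the node, tame at the specialization of $x_i$, and \'etale elsewhere. We write its conductor (the upper jump at the node) as $\nu/(p-1)$. Then $\nu$ is a positive integer, and $\nu>p-1$ for a new tail. To a wild point we attach $\nu=0$.

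Over an interior component, the inertia group is generated by a $p$-cycle. The corresponding Kummer extension gives a differential $\omega$ on a tame cover of the component, on which the Galois group acts through $\FF_p^\times$. It is logarithmic or exact, and it is logarithmic if the component carries a wild point. For a coordinate $x$ on the component, $g=(dx/\omega)^{p-1}$ is a rational function of $x$. The compatibility of these differentials at the nodes gives
\begin{equation}\label{Eorder}
\operatorname{ord}_\xi g=\sum(p-1-\nu)
\end{equation}
at each finite point $\xi$ not leading to the root. The sum is over the tails and wild points at or beyond $\xi$. If $\omega=y\,dx$, then $\omega=y^pg\,dx$. So the Cartier operator sends $g\,dx$ to $dx$ or $0$, according as $\omega$ is logarithmic or exact. In either case, all residues of $g\,dx$ vanish.

On the root, \eqref{Eorder} shows that $g$ has the form \eqref{Eg} up to a scalar, with $\ell_i\leq p-1$, $a_j\geq2$, and $\sum\ell_i-\sum a_j=2p-2$. We call it the \emph{root function} of the cover. If $m=3$, these conditions imply that the exponents form a signature, and $(\tau_j)$ is a solution.

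\begin{lemma}\label{Lshape}
Consider a cover with bad reduction.
\begin{enumerate}[(i)]
\item We have $\ell_i=p-1$ iff $x_i$ is wild, and then $x_i$ specializes to the root.
\item If $0\leq\ell_i<p-1$, the only component beyond $\ol{x}_i$ is a tail with $\nu=p-1-\ell_i$. If $a_j\leq p-1$, the only component beyond $\tau_j$ is a tail with $\nu=p-1+a_j$.
\item If $m=4$ and the $\ol{x}_i$ have transcendental cross-ratio, then all $\ell_i\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On an interior component other than the root, let $x=\infty$ lead to the root. There are at least two finite special points. At most one leads to an $x_i$, and the others are poles of $g$.

\emph{To (i):} On such a component $g$ has a pole of order at most $p-2$ at $\infty$, so the Cartier operator cannot send $g\,dx$ to $dx$. Hence it carries no wild point. The rest follows from \eqref{Eorder}.

\emph{To (ii):} Suppose the first component beyond the point is interior. In the case of $\ol{x}_i$, the form $g\,dx$ on it has a finite pole, a pole at $\infty$, and at most one zero. In the case of $\tau_j$, it has two finite poles, and vanishes only at $\infty$, to order $a_j-2$. Both contradict Lemma \ref{Lexact}.

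\emph{To (iii):} If $\ell_i<0$, then $\ol{x}_i$ and the $\tau_j$ form a solution for the other three points. There are finitely many such solutions, and the equations are defined over $\FF_p$. So the cross-ratio is algebraic.
\end{proof}

\section{Covers with a given reduction}\label{Sglue}

Let $I$ be the absolute Galois group of $k((1/x))$. For $1\leq\nu\leq2p-2$ with $\nu\neq p$, and $h\in S_r$, define $\Theta_{\nu,h}:I\to S_p\times S_r\subset S_d$ as follows. The first component is the action on the roots of $x^\nu Y^p-Y-1$. The second is tame, and sends a fixed generator of tame inertia to $h$. Put $\sigma=\nu/(p-1)$. Over the tame closure, the first component has the equation $y^p-y=x^\sigma$. Any extension of degree $p$ with conductor $\sigma$ has an equation $y^p-y=b'x^\sigma+bx^{\sigma-1}$, where $b=0$ if $\sigma\leq1$. Hence any $S_d$-torsor over $k((1/x))$ with conductor $\sigma$ becomes isomorphic to some $\Theta_{\nu,h}$ after an affine change of $x$. The change can be taken linear if $\nu<p$.

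\begin{definition}\label{Dtail}
A \emph{framed tail} of type $(\nu,h)$ is a homomorphism $\pi_1(\Gm)\to S_d$ over $k$ that is tame at $0$ and restricts to $\Theta_{\nu,h}$ on $I$. For central $f\in\rats[S_d]$, define central elements of $\rats[S_r]$ by
$$t_\nu(f)=\epsilon_\nu\sum_{h\in S_r}\ \sum_{\text{type }(\nu,h)}f(\text{monodromy at }0)\,h,\qquad t_0(f)=\sum_{h\in S_r}f(ch)\,h.$$
Here the inner sum is over framed tails, $c\in S_p$ is a $p$-cycle, and $\epsilon_\nu$ is $1/p$ if $p-1$ divides $\nu$ and $1$ otherwise. For $2\leq a\leq p-1$, put $\mathbf{w}_a=t_{p-1+a}(1)$.
\end{definition}

We will see below that these sums are finite. For central $f_1,\ldots,f_m$, put
\begin{equation}\label{Efrob}
N(f_1,\ldots,f_m)=\frac{1}{d!}[1](f_1\cdots f_m)=\sum_\chi\Big(\frac{\chi(1)}{d!}\Big)^2\prod_i\omega_\chi(f_i).
\end{equation}
This counts the covers unramified outside the $x_i$. Each is weighted by the product of the values of the $f_i$ on its local monodromies, divided by its number of automorphisms.

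\begin{lemma}\label{Lkummer}
With $\nu$ as above, write $\nu/(p-1)=s/q$ in lowest terms, and put $\rho_\nu=|p|^{p/\nu}$. Let $v$ be the class of a unit of $\OO[[\xi]]$ modulo $p$th powers. Suppose that $\xi\mapsto\zeta\xi$ acts on $v$ by $\zeta^s$ for $\zeta\in\mu_q$, and that
$$\dlog v\equiv(c\,\xi^{s-q}+c'\xi^s+\cdots)\,d\xi/\xi\pmod p,$$
where $c'$ is a unit, and $c=0$ if $\nu<p$. Then, for $\rho<1$, the $\mu_p$-torsor $v$ has \'etale reduction with conductor $s$ on the disk $|\xi^q|\leq\rho$ iff $\rho=\rho_\nu$ and $|c|\leq\rho_\nu$.
\end{lemma}

Note that $|p|<\rho_\nu<|p|^{1/2}$ when $\nu>p$.

\begin{proof}
Let $E$ be the Artin--Hasse exponential. Every element of $1+\xi\OO[[\xi]]$ is a product $\prod E(b_i\xi^i)$, and $E(\zeta X)=E(X)^\zeta$ for $\zeta\in\mu_{p-1}$. Projecting to the eigenspace, we represent $v$ by $E(b\xi^{s-q})E(b'\xi^s)\cdots$, with $b=0$ if $\nu<p$. If $\nu>p$, then $p(s-q)>s$. So $b'$ is a unit and $(s-q)b\equiv c\pmod p$. On the disk, the representative is $1+b\xi^{s-q}+b'\xi^s$ plus terms smaller than the larger of these two monomials. Their exponents are prime to $p$. By the standard description of the reduction of $\mu_p$-torsors (\cite{He}), the reduction is \'etale with conductor $s$ iff $\rho^{s/q}=|p|^{p/(p-1)}$ and $|b|\leq\rho$.
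\end{proof}

For $m=3$, part (ii) of the next proposition is a counting form of the lifting theorem of \cite{We}. We give a proof that covers $m=4$ as well. It uses Raynaud's auxiliary cover (\cite{Ra:sp}).

\begin{prop}\label{Pglue}
Fix a function $g$ of the form \eqref{Eg}, and put $\nu_i=p-1-\ell_i$. Let $N_g$ be the contribution to $N(f_1,\ldots,f_m)$ of the covers with bad reduction and root function $g$.
\begin{enumerate}[(i)]
\item If $\ell_i\geq0$ and $t_{\nu_i}(f_i)=0$ for some $i$, then $N_g=0$.
\item If $g$ comes from a simple solution and $g\,dx$ is not exact, then
$$N_g=\frac{p^{m-3}}{r!}\,[1]\Big(\prod_it_{\nu_i}(f_i)\prod_j\mathbf{w}_{a_j}\Big).$$
\end{enumerate}
\end{prop}

\begin{proof}
We use rigid patching, as in \cite{Ra:ab} and \cite{Ra:sp}. A torsor over $k((1/x))$ lifts to a torsor on the annulus $1<|x|<1+\epsilon$ for small $\epsilon$, and this lifting is fully faithful on germs. Compatibly, a torsor on $\Gm$ that is tame at $0$ lifts uniquely to a germ around the closed unit disk, branched at most at $0$. So, if a cover is given outside a closed disk and lifts $\Theta_{\nu,h}$ along the boundary, its extensions of this kind over the disk correspond to the framed tails of type $(\nu,h)$.

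\emph{To (i):} If $\nu_i=0$, then $x_i$ is wild and $f_i$ vanishes on its monodromy. Otherwise, Lemma \ref{Lshape} shows that $x_i$ lies on a tail with $\nu=\nu_i$. Group the covers according to the disk of this tail and the restriction to its complement. Each group contributes a multiple of a coefficient of $t_{\nu_i}(f_i)$.

\emph{To (ii):} Write $\ol{\tau}_j$ for the solution, and fix lifts $\tau_j^0\in W(k)$. By Lemma \ref{Lshape}, a cover with root function $g$ has no interior component except the root. Let $U$ be the complement of the closed disks corresponding to the tails. Over $U$, the cover is canonically the disjoint union of a cover of degree $p$ with group contained in $\AGL_1(\FF_p)$ and a cover of degree $r$. The $\FF_p^\times$-torsor attached to the first is $y^{p-1}=1/g$.

\emph{Step 1: Metacyclic covers.} Choose any lifts $\tau_j\in\OO$ of the $\ol{\tau}_j$, and lift $g$ by \eqref{Eg}. Let $Z$ be the smooth proper curve $y^{p-1}=1/g$ over $\OO$. Let $V$ be the space of classes of $\mu_p$-torsors on $Z_K$, branched only above the wild points, on which $\FF_p^\times$ acts as it does on $y$. Thus $V$ classifies liftings of $Z_K$ to an $\AGL_1(\FF_p)$-torsor. Locally on $Z$, and away from the wild points, a class $v\in V$ is represented by a unit. So $\dlog v$ is a well-defined differential modulo $p$, with at most simple poles above the wild points. Comparing orders at the special points gives
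$$\dlog v=\phi\,y\,dx,\qquad\phi=c_0+\sum_j\frac{c_j}{x-\tau_j},\qquad c_j\in\OO/p.$$
A logarithmic derivative $\psi$ satisfies $\partial^{p-1}\psi+\psi^p=0$, where $\partial=d/dx$, and over $k$ the converse holds. Since $y=y^pg$, this equation reads
\begin{equation}\label{Ecartier}
\partial^{p-1}(\phi g)+\phi^p=0.
\end{equation}
The map $\phi\mapsto\partial^{p-1}(\phi g)$ is linear, with values in the span of $1$ and the $(x-\tau_j)^{-p}$. It is invertible, because the solution is simple and $g\,dx$ is not exact. So \eqref{Ecartier} is an \'etale system in the $c_j$. It has $p^{n+1}$ solutions over $k$, and each lifts uniquely to $\OO/p$. Exactly $p-1$ of the solutions over $k$ are nonzero constants.

Every solution over $k$ comes from $V$, since multiplication by $p$ on the Jacobian of $Z$ is finite and flat. Let $n_0$ be the number of tails for which $p-1$ divides $\nu$. The space $V$ is $H^1$ of a rank one local system on $\proj^1_K$ minus $m+n-n_0$ points, so $|V|/|H^0|=p^{m+n-n_0-2}$. Here $H^0$ is the automorphism group of each lifting, and the torsor $Z_K$ has $p-1$ automorphisms. It follows that the $\AGL_1(\FF_p)$-torsors for which $\phi$ reduces to a nonzero constant have total weight
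\begin{equation}\label{Emass}
p^{m-3-n_0}.
\end{equation}

\emph{Step 2: The disks.} Take a cover with root function $g$, and choose each $\tau_j$ in the disk of the corresponding new tail. Every Artin--Schreier class over $k((1/\xi))$ extends uniquely to the affine line. By patching, the degree $p$ part of the cover on $U$ extends to a unique $v\in V$ with \'etale reduction above the disks. Its $\phi$ reduces to a nonzero constant. By Lemma \ref{Lkummer}, each disk has radius $\rho_\nu$, and $|c_j|\leq\rho_{p-1+a_j}$ for $j\geq1$.

We claim that the $j$th disk contains $\tau_j^0$. Let $J\subset\OO/p$ be the ideal generated by $c_1,\ldots,c_n$. Then $J^2=0$. Modulo $J$, equation \eqref{Ecartier} implies that $g\,dx$ has no residues. Since the solution is simple, $\delta_j:=\tau_j-\tau_j^0$ lies in $J$. If $g^0$ is formed with the $\tau_j^0$, then $g=g^0\big(1+\sum a_j\delta_j/(x-\tau_j^0)\big)$ modulo $p$. So
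$$c_0+\sum_j\frac{c_j+c_0a_j\delta_j}{x-\tau_j^0}$$
solves \eqref{Ecartier} for $g^0$. As $g^0$ modulo $p$ is defined over $k$, uniqueness of lifts shows that this function is constant. Thus $c_j=-c_0a_j\delta_j$ in $\OO/p$, which proves the claim.

So the disks depend only on $g$, and we may take $\tau_j=\tau_j^0$. Conversely, with this choice, every torsor counted in \eqref{Emass} has constant $\phi$. By Lemma \ref{Lkummer}, it has \'etale reduction above each disk, with the required conductor.

\emph{Step 3: Gluing.} We have shown that a cover with root function $g$ consists of a torsor counted in \eqref{Emass}, an $S_r$-torsor on $U$ branched at most at the wild points, and a framed tail for each disk. The new tails must be unramified at $0$. Since $r<p$, the $S_r$-torsors are counted by tuples of local monodromies with product $1$, each with weight $1/r!$. The factor $p^{-n_0}$ in \eqref{Emass} is the product of the $\epsilon_\nu$. This gives the formula.
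\end{proof}

The equations defining $\Theta_{\nu,h}$ give a framed tail of every type. So Step 3, with $m=3$, fits any framed tail counted by $t_\nu(f)$ for $\nu<p$, or by $\mathbf{w}_a$, into a cover with three branch points. There are finitely many such covers, so these sums are finite.

Summing over the solutions in Proposition \ref{Psolutions}(i), and dividing by $n!$ to forget their labels, we find that the covers with bad reduction contribute
\begin{equation}\label{Ethree}
\frac{1}{r!}\sum\,[1]\Big(t_{\nu_1}(f_1)\,t_{\nu_2}(f_2)\,t_{\nu_3}(f_3)\prod_{j=1}^n(a_j-1)\mathbf{w}_{a_j}\Big)
\end{equation}
to $N(f_1,f_2,f_3)$. The sum is over all $\nu_i\geq0$ and all sequences of integers $a_j\geq2$ with $\sum\nu_i+\sum a_j=p-1$.

\section{The distribution of the conductors}\label{Schar}

Call the component of a framed tail that contains the wild pole its \emph{main component}. Suppose it has genus $\gamma$, tame poles of orders $d_i$, and total ramification $R$ above $0$. The different at the wild pole has degree $p-1+\nu$, so the Hurwitz formula gives
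\begin{equation}\label{Ehurwitz}
\nu=p-1+2\gamma+\sum_i(d_i+1)-R.
\end{equation}
For a new tail, we call $a=\nu-(p-1)$ the \emph{invariant}. We call the tail \emph{stable} unless $\gamma=0$ and there is exactly one tame pole.

Define
\begin{equation}\label{EP}
P(u)=\frac{u-r}{u+p-r}\prod_{j=1}^p(u+j).
\end{equation}
This is a polynomial of degree $p$, with $P'(r)=d!/(p\cdot r!)$. Write $u_0=r,u_1,\ldots,u_{p-1}$ for its roots. Let $u(z)=z+\cdots$ be the Laurent series in $z^{-1}$ with $P(u(z))=z^p$, and define $b_a$ and $F_\nu$ by
$$u'(z)=1-\sum_{a\geq2}b_az^{-a},\qquad F(z)=\frac{zu'(z)}{u(z)-r}=\sum_{\nu\geq0}F_\nu z^{-\nu}.$$
A \emph{random cover} is the cover, unramified outside $0$, $1$, $\infty$, given by a uniformly random pair of elements of $S_d$.

\begin{prop}\label{Plaw}
For $a\leq p-1$, the number $b_a/(a-1)$ is the sum of the coefficients of $\mathbf{w}_a$. Suppose $\sum\nu_i+\sum a_j=p-1$. The probability that a random cover has bad reduction, with the values $\nu_1,\nu_2,\nu_3$ at the three branch points and new tails of invariants $a_1,\ldots,a_n$, is
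$$\frac{F_{\nu_1}F_{\nu_2}F_{\nu_3}\,b_{a_1}\cdots b_{a_n}}{pP'(r)}$$
times the number of distinct orderings of $(a_1,\ldots,a_n)$. To exclude stable tails of invariant $a$, one replaces $b_a$ by $b_a-b_a^*$, where $b_a^*$ is the part of $b_a$ coming from stable tails.
\end{prop}

\begin{proof}
For an irreducible character $\lambda$ of $S_r$, put
$$T_f^\lambda(z)=p\sum_{\nu=0}^{p-1}\omega_\lambda(t_\nu(f))\,z^{p-1-\nu},\qquad
\langle A,B\rangle_\lambda=[z^{p-1}]\frac{A(z)B(z)}{1-\sum_a(a-1)\omega_\lambda(\mathbf{w}_a)z^{-a}}.$$
The pairing is nondegenerate on polynomials of degree less than $p$.

Let $f_\lambda$ be supported on the permutations containing a $p$-cycle, with $t_0(f_\lambda)$ equal to the central idempotent of $\lambda$. Every cover counted by $N(f,f',f_\lambda)$ has bad reduction, so \eqref{Efrob} and \eqref{Ethree} agree. By the Murnaghan--Nakayama rule, $\chi(f_\lambda)=0$ unless $\chi$ is one of the $p$ characters obtained from $\lambda$ by adding a rim hook of length $p$. In that case, $\chi(f_\lambda)=\pm\lambda(1)\,d!/(p\cdot r!)$. We obtain
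\begin{equation}\label{Ebilinear}
\sum_\chi\mu_\chi\,\omega_\chi(f)\,\omega_\chi(f')=\langle T_f^\lambda,T_{f'}^\lambda\rangle_\lambda,\qquad\mu_\chi=\pm\frac{p\cdot r!\,\chi(1)}{d!\,\lambda(1)},
\end{equation}
with the sum over these $p$ characters. The left side is a bilinear form of rank $p$. Hence $f\mapsto T_f^\lambda$ is surjective, and $T_f^\lambda=0$ iff $\omega_\chi(f)=0$ for these $\chi$.

From now on take $\lambda$ trivial, drop it from the notation, and write $w_a=\omega_\lambda(\mathbf{w}_a)$. Let $\BB$ be the span of the central idempotents of the corresponding characters $\chi_0=1,\chi_1,\ldots,\chi_{p-1}$. Then $T_f$ depends only on the projection of $f$ to $\BB$, and $T$ is bijective on $\BB$. Also, for $f\in\BB$, each $t_\nu(f)$ is a multiple of the trivial idempotent of $S_r$, because the other $T^\lambda$ kill $f$.

The rim hook that gives $\chi_i$ has contents $u_i,u_i+1,\ldots,u_i+p-1$, for a suitable numbering. The sum of the transpositions acts in an irreducible representation by the sum of the contents. Divide this element by $p$, add a suitable constant, and project to $\BB$. This gives $\kappa\in\BB$ with $\omega_{\chi_i}(\kappa)=u_i$. By \eqref{Ehurwitz}, the only framed tail with $\nu<p$ and trivial monodromy at $0$ is $y^p-y=x$, so $T_1=1$. Likewise, a transposition at $0$ forces $\nu\geq p-2$. So $T_\kappa=\alpha z+\beta$, where $\alpha\geq0$ is a number of tails. Since $T$ is injective on $\BB$, we have $\alpha>0$. Put
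$$\tilde u(z)=\beta+\alpha\Big(z+\sum_{a=2}^{p-1}w_az^{1-a}\Big),$$
so that $\langle A,B\rangle=[z^{p-1}](\alpha AB/\tilde u')$.

Let $f\in\BB$ with $\deg T_f\leq p-2$. We have $N(\kappa f,f',f_\lambda)=N(\kappa,f,f',f_\lambda)$, and we compute the right side at four points whose reductions have transcendental cross-ratio. By Lemma \ref{Lshape} and Proposition \ref{Pglue}(i), only root functions with $0\leq\ell_1\leq1$, $0\leq\ell_2\leq p-2$, and $\ell_4=p-1$ contribute. For these, $\sum a_j\leq\ell_3$, so the exponents form a signature. Propositions \ref{Psolutions}(ii) and \ref{Pglue}(ii) then give
$$\langle T_{\kappa f},T_{f'}\rangle=\langle(\tilde uT_f)_+,T_{f'}\rangle.$$
Here the first term in Proposition \ref{Psolutions}(ii) accounts for $\beta+\alpha z$, and the second for the rest of $\tilde u$. So $T_{\kappa f}=(\tilde uT_f)_+$.

The series $\tilde u^j\tilde u'$ is a derivative, and so has no term in $z^{-1}$. By induction, $T_{\kappa^j}=\alpha^{-1}(\tilde u^j\tilde u')_+$ for $j\leq p-1$. Now \eqref{Ebilinear} gives
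$$\sum_i\mu_{\chi_i}u_i^j=\alpha^{-1}[z^{p-1}](\tilde u^j\tilde u')\qquad(0\leq j\leq2p-2).$$
The coefficient on the right is that of $\tilde u^{-j-1}$ in the expansion of $z^{-p}$ in powers of $\tilde u$. Hence
$$\sum_i\frac{\mu_{\chi_i}}{\tilde u-u_i}=\alpha^{-1}z^{-p}+O(z^{-2p}).$$
The left side vanishes to order $p$ at infinity, so it equals $\alpha^{p-1}/P(\tilde u)$. Since $\mu_{\chi_0}=1/P'(r)$ and $\alpha>0$, we get $\alpha=1$. Therefore $P(\tilde u)=z^p+O(1)$, so $\tilde u=u+O(z^{1-p})$. This proves that $b_a=(a-1)w_a$.

Finally, let $f=\sum_{h\in S_d}h$. Then $f=d!\,L(\kappa)$ in $\BB$, where $L(u)=P(u)/((u-r)P'(r))$. So
$$T_f=d!\,\big(L(u(z))\,u'(z)\big)_+=\frac{d!}{P'(r)}\big(z^{p-1}F(z)\big)_+.$$
Substitute this in \eqref{Ethree} and divide by $N(f,f,f)=d!$. The last assertion holds because the tails are chosen independently in Step 3 above.
\end{proof}

\begin{remark}\label{Rmass}
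Expanding $u(z)$ gives $b_2=(p^2-1)/24+r$. This can be checked directly. The stable tails of invariant $2$ are supersingular elliptic curves, and the first term is $p+1$ times the Eichler--Deuring mass. The second term comes from the map $y\mapsto y^p+y^{-1}$.
\end{remark}

\begin{lemma}\label{Lunstable}
If $a<p-1$, then $b_a-b_a^*\leq2ap\,r^{a-1}$.
\end{lemma}

\begin{proof}
Up to affine changes of coordinates, the main component of a tail that is not stable is $y\mapsto y^p+y^{1-a}$. The other components are tame and \'etale over the affine line, hence trivial. The affine maps that preserve the extension $x^\nu Y^p-Y=1$ of $k((1/x))$ form the group $\mu_\nu$, so there are at most $\nu\leq2p$ possible main components. The labels of the $p$ wild sheets are determined, since this extension has no automorphisms. The other $a-1$ sheets can be labeled in at most $r^{a-1}$ ways.
\end{proof}

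\section{Estimates}\label{Sest}

In this section $d\to\infty$ and $d^{1/2}\leq r\leq d/10$. All implied constants are absolute. Define $\delta>0$ and $z_0>0$ by
$$\frac1\delta=\sum_{i\geq1}\frac{1}{r-u_i}=\log\frac dr+o(1),\qquad z_0^p=\delta P'(r)=\delta\,(p-1)!\binom dr.$$
Then $z_0\asymp p$. We have
\begin{equation}\label{Ebounds}
\frac{|P(r-\delta y)|}{z_0^p}\leq ye^{-y}\quad(-1\leq r-\delta y\leq r),\qquad
\frac{|P(t)|}{z_0^p}\leq e^{-r}\quad(-p\leq t\leq-1).
\end{equation}
The first bound follows from $1-x\leq e^{-x}$. The second follows from $|P(t)|\leq2p\cdot p!$ and $\binom dr\geq10^r$. In particular, the critical values of $P$ have absolute value at most $z_0^p/e$, so the series $u(z)$ converges at $z_0$.

\begin{lemma}\label{Lestimates}
\begin{enumerate}[(i)]
\item We have $\sum_{\nu<p}(F_\nu z_0^{-\nu})^2=O(p)$.
\item We have $\sum_{a<p}b_az_0^{-a}\leq1+O(\delta)$.
\item Suppose $r\leq d^{3/4}$. If $a$ is even, sufficiently large, and at most $\log d/\log\log d$, then $b_a^*z_0^{-a}\gg1/(a\log^2a)$.
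\end{enumerate}
\end{lemma}

\begin{proof}
Let $n\geq1$ and $\theta=n/p$. On a large circle,
$$F_n=\frac{1}{2\pi i}\oint\frac{P(u)^\theta\,du}{u-r},\qquad b_{n+1}=-\frac{1}{2\pi i}\oint P(u)^\theta\,du.$$
Let $j(t)$ be the number of roots of $P$ greater than $t$. Collapsing the contour gives
$$F_n=\frac1\pi\int_{-p}^r\frac{|P(t)|^\theta\sin(\pi\theta j(t))}{r-t}\,dt,\qquad
b_{n+1}=\frac1\pi\int_{-p}^r|P(t)|^\theta\sin(\pi\theta j(t))\,dt.$$

\emph{To (i):} We have $j(t)=1$ on $(-1,r)$. For $n<p$, the bounds \eqref{Ebounds} give
$$|F_n|z_0^{-n}\leq\theta\int_0^\infty y^{\theta-1}e^{-\theta y}\,dy+e^{-r\theta}\log p\leq2+e^{-rn/p}\log p.$$
The sum of the squares is $O(p+(p/r)\log^2p)=O(p)$.

\emph{To (ii):} The sum over all $a$ is $1-u'(z_0)<1$. Also,
$$|b_{n+1}|z_0^{-n-1}\leq\frac{1}{z_0}\Big(\delta\int_0^\infty(ye^{-y})^\theta\,dy+pe^{-r\theta}\Big).$$
For $n\geq p-1$ this is $O(\delta e^{-\theta}/p)$. So the terms with $a\geq p$ contribute $O(\delta)$.

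\emph{To (iii):} Put $n=a-1$. On the circle $|u|=10p$, we have
$$P(u)^{1/p}=(1+O(1/p))\exp\int_0^1\log(u+px)\,dx.$$
Replacing $P^{1/p}$ by the exponential changes $b_az_0^{-a}$ by $e^{O(a)}/p=p^{-1+o(1)}$. Moreover $z_0^a\sim(p/e)^a$. Collapsing the contour again, we find
$$b_az_0^{-a}=(1+o(1))\frac e\pi\int_0^1\big(x^x(1-x)^{1-x}\big)^n\sin(\pi nx)\,dx+O(p^{-1/2}).$$
Since $n$ is odd, the integrand is symmetric about $1/2$. Its first factor decreases on $[0,1/2]$, so the integral over $[0,1/2]$ is at least the integral over $[0,2/n]$. On $[0,1/(n\log n)]$ that factor is $\gg1$, so $[0,1/n]$ contributes $\gg1/(n\log^2n)$. On $[1/n,2/n]$ it is at most $1/n$, so this interval contributes at least $-1/n^2$. This proves the bound for $b_a$. By Lemma \ref{Lunstable}, $(b_a-b_a^*)z_0^{-a}=O(p^{-1/5})$.
\end{proof}

\begin{prop}\label{Pprob}
\begin{enumerate}[(i)]
\item A random cover has bad reduction with probability $1-1/e+o(1)$.
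\item If $a\leq p-1$ and $b_a^*>0$, then it has bad reduction with no stable tail of invariant $a$ with probability $O(\delta z_0^a/b_a^*)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{To (i):} By Proposition \ref{Plaw} and the identity $u'=pz^{p-1}/P'(u)$, the probability is
$$\frac{1}{pP'(r)}[z^{1-p}]\frac{F(z)^3}{u'(z)}=\frac{1}{2\pi i}\oint\frac{P(u)^2\,du}{P'(r)(u-r)^3P'(u)}.$$
The residue at $r$ is $1$. At a zero $c$ of $P'$, the residue is
$$\frac{-P(c)}{P'(r)\,(c-r)^3\sum_i(c-u_i)^{-2}}.$$
If $c\in[-p,-1]$, this is at most $\delta e^{-r}$ in absolute value, by \eqref{Ebounds}. The only other zero is $c=r-x$, where $1/x=\sum_{i\geq1}1/(r-u_i-x)$. Thus $x\leq\delta$ and $1/x=1/\delta+O(1/r)$. It follows that $x\sim\delta$, that $P(c)\sim-\delta P'(r)/e$, and that $\sum_i(c-u_i)^{-2}\sim\delta^{-2}$. So this residue tends to $-1/e$.

\emph{To (ii):} The probability is
$$\frac{1}{pP'(r)}[z^{1-p}]\frac{F(z)^3}{1-B(z)},\qquad B(z)=\sum_{j<p}b_jz^{-j}-b_a^*z^{-a}.$$
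By Proposition \ref{Plaw}, $B$ has nonnegative coefficients. Put $\beta_a=b_a^*z_0^{-a}$. We may assume that $\beta_a/\delta$ is large. Then $B(z_0)\leq1-\beta_a/2$, by Lemma \ref{Lestimates}(ii). By Lemma \ref{Lestimates}(i) and the Cauchy--Schwarz inequality, $[z^{-n}]F^3=O(p^2z_0^n)$ for $n<p$. So the probability is
$$O\Big(\frac{z_0^{p-1}}{pP'(r)}\cdot\frac{p^2}{\beta_a}\Big)=O\Big(\frac{\delta}{\beta_a}\Big).\qedhere$$
\end{proof}

\section{Fields of moduli}\label{Smain}

For a three-point cover with field of moduli $M$, write $e_p$ for the ramification index of the prime of $M$ determined by $\ol{\rats}\subset K$. If the cover has good reduction, then $e_p=1$ (\cite{Be}). The following lemma is a weak form of the description of the inertia action in \cite{We}.

\begin{lemma}\label{Lindex}
Suppose a three-point cover has a stable tail of invariant $a$. Then $e_p$ is divisible by $(p-1+a)/q$ for some divisor $q\leq2a+2$ of $p-1+a$.
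\end{lemma}

\begin{proof}
Put $\nu=p-1+a$. By Step 2 in the proof of Proposition \ref{Pglue}, a coordinate on the tail is $(x-\tau^0)/\varpi$, where $\tau^0\in W(k)$ and $\varpi^\nu=p^p$. The character $\sigma\mapsto\sigma(\varpi)/\varpi$ maps $\Gal(\ol{K}_0/K_0)$ onto $\mu_\nu$. The subgroup fixing $M$ has index $e_p$. If its image is $\mu_q$, then $\nu/q$ divides $e_p$.

This subgroup preserves the isomorphism class of the cover and acts trivially on $k$. So multiplication by a generator of $\mu_q$ lifts to an automorphism of the main component, which fixes the wild pole and permutes the tame poles. Since the tail is stable, this automorphism has finite order. Some power of it has order prime to $p$ and divisible by $q$. If the genus $\gamma$ is positive, Wiman's bound for a tame automorphism with a fixed point gives $q\leq4\gamma+2$. If $\gamma=0$, there are at least two tame poles, and $q$ is at most their number. In both cases, $q\leq2a+2$ by \eqref{Ehurwitz}.
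\end{proof}

It makes no difference whether we use random covers or uniformly chosen isomorphism classes of three-point covers. Indeed, a random pair in $S_d$ is transitive with probability $1-o(1)$. The number of pairs up to conjugation is the sum of the orders of the centralizers of the conjugacy classes, which is $(1+o(1))\,d!$. Hence almost all conjugation orbits on pairs are free, and the two distributions differ by $o(1)$ in total variation.

\begin{theorem}\label{Tmain}
Let $d\to\infty$, and put $D=d^{\,\log d/(\log\log d)^3}$.
\begin{enumerate}[(i)]
\item Let $p$ be a prime with $d^{1/2}\leq d-p\leq d^{3/4}$. Among the three-point covers of degree $d$, a proportion $1/e+o(1)$ have $e_p=1$, and a proportion $1-1/e+o(1)$ have $e_p\geq D$.
\item A proportion at least $1-1/e-o(1)$ of the three-point covers of degree $d$ have at least $D$ conjugates under $\Gal(\ol{\rats}/\rats)$.
\end{enumerate}
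\end{theorem}

\begin{proof}
\emph{To (i):} By Proposition \ref{Pprob}(i), it suffices to show that the probability of bad reduction with $e_p<D$ is $o(1)$. Put $A=10\log d/(\log\log d)^3$, and let $a$ be an even integer in $[A/2,A]$. We have $\delta=O(1/\log d)$. By Lemma \ref{Lestimates}(iii) and Proposition \ref{Pprob}(ii), the probability of bad reduction with no stable tail of invariant $a$ is
$$O\Big(\frac{A\log^2A}{\log d}\Big)=o(1).$$
By Markov's inequality, outside an event of probability $o(1)$, every bad reduction has stable tails with $s\geq A/9$ distinct invariants $a\leq A$.

Lemma \ref{Lindex} then gives $s$ divisors of $e_p$, each at least $p/(2A+2)$. The greatest common divisor of any two of them divides the difference of their invariants, so it is at most $A$. The least common multiple of a set of positive integers is at least their product divided by the product of their pairwise greatest common divisors. Since $s\leq A$ and $A\log A=o(\log p)$, we obtain
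$$e_p\geq\Big(\frac{p}{2A+2}\Big)^sA^{-s^2}=p^{(1-o(1))s}\geq d^{A/10}=D.$$

\emph{To (ii):} For large $d$, there is a prime $p$ as in (i), by Ingham's theorem that consecutive primes near $d$ differ by $O(d^{5/8+\epsilon})$ (\cite{In}). The number of conjugates is $[M:\rats]\geq e_p$.
\end{proof}

\begin{theorem}\label{Tdisc}
For every $\epsilon>0$ there is $c>0$ with the following property. For large $d$, a proportion at least $1-1/e-\epsilon$ of the three-point covers of degree $d$ have a field of moduli with root discriminant at least $e^{cd}$.
\end{theorem}

\begin{proof}
Let $c_1>0$ be small, and consider the primes $p$ with $d^{1/2}\leq d-p\leq c_1d$. By Remark \ref{Rmass} and Lemma \ref{Lunstable}, $b_2^*z_0^{-2}\gg1$. Also, $\delta\leq1/\log(1/c_1)+o(1)$. By Proposition \ref{Pprob} and Lemma \ref{Lindex}, we can choose $c_1$ so that $e_p>1$ with probability at least $1-1/e-\epsilon/2$ for each of these primes.

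Let $\theta_p$ be the proportion of embeddings $M\to\ol{\rats}_p$ that induce a ramified prime. The uniform distribution on three-point covers is Galois invariant, so the mean of $\theta_p$ is the probability that $e_p>1$. Let $\theta\in[0,1]$ be the average of the $\theta_p$ with weights $\log p$. Its mean is at least $1-1/e-\epsilon/2$, so $\theta\geq\epsilon/2$ with probability at least $1-1/e-\epsilon$. The logarithm of the root discriminant of $M$ is at least $\frac12\sum\theta_p\log p$, and $\sum\log p\sim c_1d$ by the prime number theorem. So we may take $c=\epsilon c_1/5$.
\end{proof}

\end{document}
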